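\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\nd}{\medskip\noindent}

\title{Global minimality of the degree-one magnetic Ginzburg-Landau vortex in the whole type II regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\lambda\geq1$, consider the magnetic Ginzburg-Landau energy
$$\int_{\R^2}\frac12|(\nabla-iA)u|^2+\frac12(\curl A)^2+\frac\lambda8(1-|u|^2)^2\,dx.$$
We prove that, up to the invariances of the energy, the symmetric vortex of degree one is the only minimizer among all configurations of nonzero degree. It is also the only solution of least positive energy. This settles the conjecture of Jaffe and Taubes on minimizers of degree $\pm1$ for all type II couplings. It was known for $\lambda=1$ and for large $\lambda$.
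\end{abstract}

\section{Introduction}

Let $\lambda\geq 1$. A \emph{configuration} is a pair $u\in H^1_{loc}(\R^2;\C)$, $A\in H^1_{loc}(\R^2;\R^2)$ of finite energy
$$E(u,A):=\int_{\R^2}e(u,A)\,dx,\qquad e(u,A):=\frac12|Du|^2+\frac12h^2+\frac\lambda8(1-|u|^2)^2,$$
where $D=\nabla-iA$ and $h=\curl A$ is the magnetic field. The range $\lambda>1$ describes type II superconductors. Denoting the current by $j=\im(\bar uDu)$, critical points solve
\be\label{GL}
-D\cdot Du=\frac\lambda2u(1-|u|^2),\qquad (\partial_2h,-\partial_1h)=j\qquad\text{in }\R^2.
\ee
The vorticity
$$\mu:=\curl(j+A)=2\im(\overline{D_1u}\,D_2u)+(1-|u|^2)h$$
satisfies $|\mu|\leq 2e(u,A)$, and the \emph{degree} is the integer $\deg(u,A):=\frac1{2\pi}\int_{\R^2}\mu\,dx$. Two configurations are called \emph{equivalent} if they differ by a translation, a gauge transformation $(u,A)\mapsto(ue^{i\chi},A+\nabla\chi)$ and possibly the conjugation $(u,A)\mapsto(\bar u,-A)$. Those equivalent to $(1,0)$ are called \emph{trivial}.

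In polar coordinates, the symmetric configurations of degree one are
$$[f,b]:=\big(f(r)e^{i\theta},\,(1-b(r))\nabla\theta\big).$$
Plohr \cite{P} and Berger and Chen \cite{BC} constructed a smooth solution of \eqref{GL} of this form, with finite energy and
\be\label{class}
0<f\leq1,\quad 0<b\leq 1\quad\text{in }(0,\infty),\qquad f(\infty)=1,\quad b(\infty)=0.
\ee
There is only one such solution (see Lemma \ref{l:unique}). We call it \emph{the vortex} and denote its energy by $\mathcal E_\lambda$.

\subsection{Main result}

The conjectures of Jaffe and Taubes \cite[Chapter III]{JT} predict in particular that the energy has a minimizer in degree $\pm1$ and that this minimizer is symmetric. We prove this for every $\lambda\geq1$, in the following stronger form.

\begin{thm}\label{t:main}
Let $\lambda\geq1$ and let $(u,A)$ be a configuration such that

(i) $\deg(u,A)\neq0$, \quad or \quad (ii) $(u,A)$ is a nontrivial solution of \eqref{GL}.

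\noindent Then $E(u,A)\geq\mathcal E_\lambda$, with equality if and only if $(u,A)$ is equivalent to the vortex.
\end{thm}

The heart of the matter is a symmetrization result for solutions. It requires no minimality, no stability and no information on the degree.

\begin{thm}\label{t:sym}
Let $\lambda\geq1$ and let $(u,A)$ be a smooth solution of \eqref{GL} of finite energy with $u(0)=0$. Then there is a configuration $[f,b]$ of degree one satisfying \eqref{class} such that $E(u,A)\geq E([f,b])$. If equality holds, then $(u,A)$ is equivalent to $[f,b]$ by a smooth change of gauge and possibly a conjugation.
\end{thm}

The profile $f$ depends on the solution and is built in Section \ref{s:profile}. Theorem \ref{t:sym} is proved in Section \ref{s:sym} and Theorem \ref{t:main} in Section \ref{s:main}. Section \ref{s:opt} discusses the assumptions. We do not treat $\lambda<1$. Nor do we prove the other predictions of \cite{JT} for $\lambda>1$, such as the nonexistence of minimizers of degree $|N|\geq2$.

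\subsection{Related works}

For $\lambda=1$, Theorem \ref{t:main} follows from Taubes' classification of solutions \cite{JT}, which relies on a first order system available only at that coupling. For $\lambda$ large enough, existence and symmetry of minimizers of degree $\pm1$ were obtained by asymptotic analysis in the work of Rivi\`ere \cite{R} and of Pacard and Rivi\`ere \cite{PR}. For arbitrary $\lambda$, Gustafson and Sigal \cite{GS} proved that the vortex is linearly stable. To our knowledge, global minimality was open for the intermediate couplings. Within the symmetric class, uniqueness was shown by Alama, Bronsard and Giorgi \cite{ABG} for $\lambda\geq4$ (in our normalization).

Without magnetic field, symmetry of locally minimizing entire solutions is due to Mironescu \cite{M}, together with Sandier \cite{Sa} and Shafrir \cite{Sh}. We use Mironescu's device of dividing $u$ by a radial profile centered at one of its zeros, and the related energy splitting of Lassoued and Mironescu \cite{LM}.

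\subsection{Motivation}

A related result is the modulus estimate of Ignat, Kurzke and Lamy \cite{IKL} for the system without magnetic field. They show that, for solutions which need not minimize, a single point where $|u|$ is far from $1$ has a definite energy cost. To do so they write the Pohozaev identity on balls around that point and integrate the energy of the circles over all scales. Here we also use a Pohozaev identity on circles, and the cost of a zero is exactly $\mathcal E_\lambda$.

The obstacle is that $h^2$ enters the Pohozaev identity with the sign opposite to that of the potential. If one divides $u$ by the profile of the vortex, as in \cite{M}, terms coupling $h$ and $|u|$ remain, and they have no sign. The new ingredient is to choose the profile and the weight of the Pohozaev identity according to the magnetic field of the given solution, by a fixed point argument, so that these terms complete a square.

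In return we obtain a modulus estimate in the spirit of \cite{IKL}, with the sharp energy threshold.

\begin{cor}\label{c:mod}
Let $\lambda\geq 1$, $\eta<\mathcal E_\lambda$ and $\delta>0$. There is $R>0$ such that $|u(0)|\geq1-\delta$ for every smooth solution of \eqref{GL} in $B(0,R)$ with $|u|\leq1$ and energy at most $\eta$.
\end{cor}

\subsection*{Notations}

We set $t=\log r$. A prime stands for $d/dr$ and a dot for $\partial_t=r\partial_r$. The mean over $\theta$ is denoted by $\av{\cdot}$. To a positive function $f(r)$ we associate
$$y:=\dot f/f,\qquad V:=1-f^2,$$
and for a function $m(r)$ we set
$$\cL_mf:=-\ddot f+mf-\frac\lambda2r^2f(1-f^2).$$
Finally, $F(r):=r/\sqrt{r^2+8}$. Since $\dot F=F(1-F^2)$ and $r^2(1-F^2)=8F^2$,
\be\label{sub}
\cL_mF\leq-3F^5<0\qquad\text{whenever } m\leq1 .
\ee

\section{A radial profile adapted to the magnetic field}\label{s:profile}

In the next statement, $H$ will later be the circular mean of $h$.

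\begin{pro}\label{p:profile}
Let $H$ be continuous on $[0,\infty)$ with $\int_0^\infty H^2r\,dr<\infty$. There exist $f\in C^{1,1}_{loc}(0,\infty)$, $z,m\in C^1(0,\infty)$ and $r_*\in(0,\infty]$ with the following properties.
\begin{itemize}
\item[(a)] In $(0,r_*)$ we have $F\leq f<1$ and $\cL_mf=0$. If $r_*<\infty$, then $f=1$ in $[r_*,\infty)$ and $m(r_*)\leq0$.
\item[(b)] In $(0,\infty)$ we have $|m|\leq C(1+r)$ and
\be\label{zm}
z'=z^2+\frac zr-f^2,\qquad m'=-zm-\frac{r^2H^2}{z}.
\ee
\item[(c)] As $r\to0$, $m\to1$, $y\to1$ and $f/r$ has a finite positive limit.
\item[(d)] We have $0\leq y\leq1$, $0<z\leq f$, and $z>\frac12$ in $[4,\infty)$. Moreover,
\be\label{Lambda}
\Lambda:=r(1+r^2)f+2(2+r^2)y-2r^2>0\qquad\text{for all }r\neq1.
\ee
\end{itemize}
\end{pro}

The proof has three parts.

\nd{\bf Part 1 of the proof of Proposition \ref{p:profile}.} We solve an obstacle problem for $f$ when $m$ is given. We begin with a comparison principle of Brezis-Oswald type \cite{BO}.

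\begin{lem}\label{l:comp}
Let $m$ be continuous and let $f_1,f_2\in C^{1,1}_{loc}(0,\infty)$ take values in $(0,1]$, with $f_i(\infty)=1$ and $f_i,\dot f_i\to0$ as $r\to0$. If $\cL_mf_1\leq0$ a.e., and $\cL_mf_2\geq0$ a.e.\ in $\{f_2<1\}$, then $f_1\leq f_2$.
\end{lem}

\begin{proof}
On a component of $\{f_1>f_2\}$ we have $f_2<1$, so $w=f_2\dot f_1-f_1\dot f_2$ satisfies $\dot w\geq\frac\lambda2r^2f_1f_2(f_1^2-f_2^2)>0$. At the left endpoint $w\geq0$, also when this endpoint is $r=0$. Hence $f_1/f_2$ increases on the component. This is impossible, since $f_1/f_2>1$ there and $f_1/f_2\to1$ at the right endpoint, finite or not.
\end{proof}

\begin{lem}\label{l:obst}
Let $m\leq1$ be locally Lipschitz on $[0,\infty)$ with $m(0)=1$. There is exactly one $f\in C^{1,1}_{loc}(0,\infty)$ such that
\be\label{obst}
F\leq f\leq1,\qquad \cL_mf\leq0\ \text{ a.e.},\qquad\cL_mf=0\ \text{ in }\{f<1\}.
\ee
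Moreover $f<1$ wherever $m>0$, and $f$ has the behavior (c) at $0$.
\end{lem}

\begin{proof}
Minimize $\int_{-T}^T\big(\dot f^2+mf^2+\frac\lambda4r^2V^2\big)dt$ under the constraints $F\leq f\leq1$ and $f=F$ at $t=\pm T$. A minimizer satisfies $\cL_mf\geq0$ weakly in $\{f<1\}$. It cannot touch $F$ at an interior point, because by \eqref{sub} the function $f-F\geq 0$ would be strictly concave in $t$ near that point. Hence $\cL_mf\leq0$ weakly, with equality in $\{f<1\}$.

In particular $f$ is semiconvex, so it is differentiable with $\dot f=0$ at every point of $\{f=1\}$. Thus $f\in C^{1,1}$ and
\be\label{C11}
|\ddot f|\leq|m|+\lambda r^2\quad\text{a.e.}
\ee
Letting $T\to\infty$ along a subsequence gives a solution of \eqref{obst}.

Let now $f$ be any solution of \eqref{obst}. If $f=1$ and $m>0$ at some point, then $f$ is strictly convex in $t$ near a maximum point, which is absurd. So $\ddot f=(1+O(e^t))f$ as $t\to-\infty$. Regarded as a linear equation with an integrable perturbation, this has a basis of solutions with $(f,\dot f)\sim e^{\pm t}(1,\pm1)$. As $f$ is positive and bounded, (c) follows. Uniqueness is then given by Lemma \ref{l:comp}.
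\end{proof}

\nd{\bf Part 2 of the proof of Proposition \ref{p:profile}.} We find $f$ as a fixed point in the closed convex set $\mathcal K=\{f\in C(0,\infty):F\leq f\leq1\}$, endowed with locally uniform convergence.

Let $f\in\mathcal K$. The interval $[0,1]$ is invariant for the first equation in \eqref{zm} when $r$ decreases. Solving backwards from $z(R)=0$ and letting $R\to\infty$, we get a solution $z:(0,\infty)\to[0,1]$. It has the following property:
\be\label{zcomp}
\text{if $\zeta\geq0$ is bounded and }\ \zeta'\leq\zeta^2+\frac\zeta r-f^2,\ \text{ then }z\leq\zeta.
\ee
Indeed $(z-\zeta)'\geq(z+\zeta+\frac1r)(z-\zeta)$, so $z-\zeta$ would grow at least linearly after any point where it is positive. In particular $z$ is unique.

If $z\leq\frac12$ at some $r\geq4$, then $z'\leq\frac14+\frac18-\frac23<0$ from there on, which contradicts $z\geq0$. So $z>\frac12$ in $[4,\infty)$. The function $c:=z/r$ satisfies $c'=zc-f^2/r\leq c$, whence $c\geq e^{-4}/8$ in $(0,4]$. We can therefore define
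\be\label{bm}
b(r):=\exp\Big(-\int_0^rz\Big),\qquad m(r):=b(r)\Big(1-\int_0^r\frac{\xi^2H(\xi)^2}{z(\xi)b(\xi)}\,d\xi\Big).
\ee
Then $m$ solves the second equation in \eqref{zm}, $m(0)=1$ and $m\leq1$. It is Lipschitz on bounded intervals, uniformly for $f\in\mathcal K$. Since $b$ decreases and $\int H^2r\,dr<\infty$, we also have $|m|\leq C(1+r)$.

Let $\Phi(f)\in\mathcal K$ be the solution of \eqref{obst} for this $m$. By \eqref{C11}, $\Phi(\mathcal K)$ is relatively compact. If $f_n\to f$ in $\mathcal K$, then $z_n\to z$ by compactness and uniqueness, and $m_n\to m$ by dominated convergence. Every limit point of $\Phi(f_n)$ then solves \eqref{obst}, so $\Phi(f_n)\to\Phi(f)$. By the Schauder-Tychonoff theorem, $\Phi$ has a fixed point $f$. It satisfies (b) and (c).

\nd{\bf Part 3 of the proof of Proposition \ref{p:profile}.} We prove (a) and (d). By \eqref{bm} there is $r_0\in(0,\infty]$ such that $m$ is positive and decreasing in $(0,r_0)$, and $m\leq0$ in $[r_0,\infty)$.

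In $[r_0,\infty)$, $f$ is a positive concave function of $t$, hence nondecreasing. As $f<1$ in $(0,r_0)$, this gives (a) with some $r_*\geq r_0$. Moreover
\begin{align}
\dot y&=m-y^2-\frac\lambda2r^2V&&\text{in }(0,r_*),\label{y1}\\
\ddot y+2y\dot y&\leq-\lambda r^2(V-f^2y)&&\text{in }(0,r_0).\label{y2}
\end{align}
From $\dot y\leq1-y^2$ and $y(0+)=1$ we get $y\leq1$. Thus $f'\leq f/r$, and \eqref{zcomp} yields $z\leq f$. If $y$ were negative somewhere, then it would have a negative local minimum in $(0,r_0)$, because $y(0+)=1$ and $f(\infty)=1$. This contradicts \eqref{y2}, so $y\geq0$.

It remains to prove \eqref{Lambda}, which needs a quantitative lower bound on $y$.

\begin{lem}\label{l:alt}
At every $r<r_*$, either $6f^2y>V$ or $8y^2>r^2V^2$.
\end{lem}

\begin{proof}
{\bf Step 1.} \emph{If $f^2y<V$ at $r$, then $\dot y(r)\leq0$.} This is clear from \eqref{y1} if $r\geq r_0$. Suppose $r<r_0$ and $\dot y(r)>0$. Since $y\leq1=y(0+)$, there is $r_1\in(0,r)$ with $\dot y(r_1)=0$ and $\dot y>0$ in $(r_1,r]$. Then $\ddot y(r_1)\geq0$. But $f$ and $y$ are not larger at $r_1$ than at $r$, so $f^2y<V$ at $r_1$. This contradicts \eqref{y2}.

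\nd{\bf Step 2.} \emph{An integral inequality.} In $(0,r_*)$ we have $\partial_t(\dot f^2)=m\,\partial_t(f^2)+\frac\lambda4r^2\partial_t(V^2)$, and both sides vanish beyond $r_*$. We integrate from $r$ to $\infty$. As $f$ is nondecreasing, $m_+$ is nonincreasing and $V\leq8/r^2$, we obtain at the point $r$
\be\label{fwd}
f^2y^2+m_+V\geq\frac\lambda4r^2V^2(1+I),\qquad I:=\int_1^\infty\frac{V(r\sqrt\xi)^2}{V(r)^2}\,d\xi.
\ee
If $m(r)\leq0$, this gives the second alternative.

\nd{\bf Step 3.} \emph{Conclusion.} Assume that $m>0$ and $6f^2y\leq V$ at $r$. By Step 1 and \eqref{y1}, $m\leq y^2+\frac\lambda2r^2V$ at $r$. Hence \eqref{fwd} gives
\be\label{yI}
y^2\geq\frac\lambda4r^2V^2(I-1).
\ee
Let $[1,\xi_1)$ be the maximal interval of values of $\xi$ for which $f^2y<V$ at $r\sqrt\xi$. On it, $y$ is nonincreasing by Step 1, and $f^2(r\sqrt\xi)\leq\xi f^2(r)$ because $y\leq1$. Thus
$$(f^2y)(r\sqrt\xi)\leq\frac\xi6V(r),\qquad\frac{d}{d\xi}V(r\sqrt\xi)=-\frac{(f^2y)(r\sqrt\xi)}\xi\geq-\frac{V(r)}6 .$$
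So $V(r\sqrt\xi)\geq\frac{7-\xi}6V(r)$ on this interval, and therefore $\xi_1\geq\frac72$. It follows that
$$I\geq\int_1^{7/2}\Big(\frac{7-\xi}6\Big)^2d\xi=\frac{1385}{864}>\frac32 .$$
As $\lambda\geq1$, \eqref{yI} gives $8y^2>r^2V^2$.
\end{proof}

We now write
$$\Lambda=r(r-1)^2f+2\big((2+r^2)y-r^2(1-f)\big).$$
For $r\geq r_*$ this equals $r(r-1)^2$. Let $r<r_*$. If $8y^2>r^2V^2$, the last bracket is positive, since $2+r^2\geq\sqrt8\,r$ and $V\geq1-f$. Otherwise $y>V/(6f^2)\geq\xi/3$, where $\xi:=(1-f)/f$, and
$$\frac\Lambda f>r(r-1)^2+\frac23\,\xi\big((2+r^2)\xi-2(r^2-1)\big).$$
The right-hand side is nonnegative if $r\leq1$. If $r>1$, we minimize over $\xi$ and use $(r+1)^2\leq\frac32(2+r^2)$ to bound it below by
$$(r-1)^2\Big(r-\frac{2(r+1)^2}{3(2+r^2)}\Big)\geq(r-1)^3 .$$
This proves \eqref{Lambda} and Proposition \ref{p:profile}.\qed

\section{Proof of Theorem \ref{t:sym}}\label{s:sym}

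By \eqref{GL}, $\Delta|u|^2=2|Du|^2+\lambda|u|^2(|u|^2-1)$. Hence $(|u|^2-1)_+$ is subharmonic. It belongs to $L^2(\R^2)$, so it vanishes:
\be\label{max}
|u|\leq1 .
\ee
After the smooth gauge transformation $\chi(x)=-\int_0^1A(\xi x)\cdot x\,d\xi$, we have $A=\alpha\nabla\theta$ with $\alpha=O(r^2)$ near $0$. Setting $D_\theta=\partial_\theta-i\alpha$, the system reads
\be\label{polar}
\begin{gathered}
\ddot u+D_\theta^2u+\frac\lambda2r^2u(1-|u|^2)=0,\qquad\dot\alpha=r^2h,\\
\dot h=-\im(\bar uD_\theta u),\qquad\partial_\theta h=\im(\bar u\dot u).
\end{gathered}
\ee
The energy is $E(u,A)=\pi\int_\R G\,dt$, where
$$G:=\Big\langle|\dot u|^2+|D_\theta u|^2+r^2h^2+\frac\lambda4r^2(1-|u|^2)^2\Big\rangle .$$
Let $H:=\av h$ and $\beta:=\av{(h-H)^2}$. Let $f,z,m,r_*$ be given by Proposition \ref{p:profile}, let $c=z/r$, and let $b$ be as in \eqref{bm}. Then \eqref{class} holds. We set $\hat m=m$ for $r<r_*$ and $\hat m=0$ for $r>r_*$, so that $\cL_{\hat m}f=0$ for $r\neq r_*$. The equations \eqref{zm} become
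\be\label{cm}
\dot c=z^2-f^2,\qquad-c\,\dot m=z^2m+r^2H^2 .
\ee
Finally we define $v:=u/f$, $s:=|v|^2-1$ and
$$K:=\av{|\dot v|^2},\quad\Theta:=\av{|D_\theta v|^2},\quad\Pi:=\frac\lambda4r^2f^2\av{s^2},\quad J:=\av{\im(\bar vD_\theta v)}.$$
In Steps 1--4, $r\neq r_*$.

\nd{\bf Step 1.} \emph{The Pohozaev identity on circles.} We claim that $M:=\Theta-K+\Pi-\hat m\av s$ satisfies
\be\label{poho}
\dot M=4yK+2(1+y)\Pi-\dot{\hat m}\av s-2r^2HJ+\frac{r^2}{f^2}\dot\beta .
\ee
Indeed, $v$ solves
$$-D_\theta^2v=\ddot v+2y\dot v+\hat mv-\frac\lambda2r^2f^2sv .$$
Using \eqref{polar} and integrating by parts in $\theta$, we get
\begin{align*}
\dot\Theta&=-2\operatorname{Re}\av{\overline{\dot v}\,D_\theta^2v}-2r^2\av{h\im(\bar vD_\theta v)}\\
&=\dot K+4yK+\hat m\,\partial_t\av s-\frac\lambda4r^2f^2\,\partial_t\av{s^2}+\frac{r^2}{f^2}\,\partial_t\av{h^2}.
\end{align*}
Since $\av{h^2}=H^2+\beta$ and $\dot H=-f^2J$, this is \eqref{poho}.

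\nd{\bf Step 2.} \emph{Splitting of the energy.} We have
$$|\dot u|^2=f^2|\dot v|^2+\dot f^2+\partial_t(f\dot fs)-f\ddot fs,\qquad1-|u|^2=V-f^2s .$$
Let $G_0:=\dot f^2+\frac\lambda4r^2V^2$. The equation $\cL_{\hat m}f=0$ then gives
\be\label{split}
G=G_0+\partial_t\big(f\dot f\av s\big)+f^2(M+2K)+r^2(H^2+\beta).
\ee

\nd{\bf Step 3.} \emph{Completing the square.} Define
$$\Xi:=cM-\frac{cr^2}{f^2}\beta-f\dot f\av s .$$
By \eqref{cm}, we have $f^2M+\partial_t(cM)=z^2M+c\dot M$ and
\begin{gather*}
z^2M-c\,\dot{\hat m}\av s=z^2(\Theta-K+\Pi)+r^2H^2\av s\,\mathbf 1_{r<r_*},\\
\partial_t\Big(\frac{cr^2}{f^2}\Big)=\frac{r^2}{f^2}\big(z^2-f^2+2c(1-y)\big).
\end{gather*}
Furthermore,
$$z^2\Theta-2cr^2HJ+r^2H^2(1+\av s)=r^2\av{|cD_\theta v-iHv|^2}.$$
Combining these relations with \eqref{poho} and \eqref{split}, we arrive at the identity
\be\label{key}
G+\dot\Xi=G_0+Q,
\ee
where
\begin{align*}
Q:={}&r^2\av{|cD_\theta v-iHv|^2}+\big(z^2+2c(1+y)\big)\Pi\\
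&-r^2H^2\av s\,\mathbf 1_{r>r_*}+\kappa_1K+\kappa_2\frac\beta{f^2},
\end{align*}
$$\kappa_1:=2f^2-z^2+4cy,\qquad\kappa_2:=r^2\big(2f^2-z^2-2c(1-y)\big).$$

\nd{\bf Step 4.} \emph{Positivity of $Q$.} The first two terms are nonnegative. So is the third, because $s=|u|^2-1\leq0$ for $r\geq r_*$.

The coefficient $\kappa_2$ may be negative. However, $\partial_\theta h=f\im(\bar u\dot v)$ by \eqref{polar}. Wirtinger's inequality and \eqref{max} thus give
\be\label{wirt}
\beta\leq\av{(\partial_\theta h)^2}\leq f^2K .
\ee
Therefore
$$\kappa_1K+\kappa_2\frac{\beta}{f^2}\geq\min(\kappa_1,\kappa_1+\kappa_2)\,K.$$
Since $0<z\leq f$, we have $2f^2-z^2\geq fz=crf$. Hence $\kappa_1>0$, and by \eqref{Lambda}
$$\kappa_1+\kappa_2=(1+r^2)(2f^2-z^2)+2c\big((2+r^2)y-r^2\big)\geq c\Lambda>0\qquad\text{for }r\neq1 .$$
So $Q\geq0$. Moreover, if $Q=0$ a.e., then
\be\label{eqcase}
K=\Pi=0\qquad\text{and}\qquad cD_\theta v=iHv .
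\ee

\nd{\bf Step 5.} \emph{The boundary terms.} Near $r=0$, both $c\leq f/r$ and $c'=zc-f^2/r$ are bounded, so $c$ has a finite limit $c(0)$. Here we use that $u(0)=0$: we have $u=\ell+O(r^2)$ and $\nabla u=\nabla\ell+O(r)$ for an $\R$-linear map $\ell$. Such a map satisfies $\dot\ell=\ell$ and $\av{|\partial_\theta\ell|^2}=\av{|\ell|^2}$. By Proposition \ref{p:profile}(c), $v$ is bounded near $0$ and
$$K\to0,\qquad\Pi\to0,\qquad\Theta-\av{|v|^2}\to0,\qquad\beta\to0 .$$
Thus $M\to1$ and $\Xi\to c(0)$ as $r\to0$.

If $r_*<\infty$, the only discontinuous term of $\Xi$ is $-c\hat m\av s$. Its jump at $r_*$ equals $cm\av s$, which is nonnegative since $m\leq0$ and $s\leq0$ there.

As $\int G\,dt<\infty$, there are radii $R_k\to\infty$ with $G(R_k)\to0$. Since $V\leq8/r^2$, along these radii $\Theta\to0$ and $r^2\av{s^2}\to0$. Using $c\leq1/r$, $|m|\leq C(1+r)$ and $0\leq\dot f\leq1$, we get $\limsup_k\Xi(R_k)\leq0$.

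Integrating \eqref{key}, we conclude that
\be\label{final}
\frac1\pi E(u,A)\geq\int_\R G_0\,dt+c(0)+\int_\R Q\,dt .
\ee

\nd{\bf Step 6.} \emph{Conclusion.} We have $\dot b=-rzb$, so \eqref{cm} gives $-\partial_t(cb^2)=f^2b^2+\dot b^2/r^2$. Hence
$$\int_\R G_0\,dt+c(0)=\int_\R\Big(\dot f^2+f^2b^2+\frac{\dot b^2}{r^2}+\frac\lambda4r^2V^2\Big)dt=\frac1\pi E([f,b]).$$
The pair $[f,b]$ is locally Lipschitz on $\R^2$, because $f/r$, $f'$ and $b'/r=-cb$ are bounded. Its vorticity in $B(0,r)$ is $2\pi(f^2b+1-b)$, so its degree is one. By \eqref{final}, $E(u,A)\geq E([f,b])$.

In case of equality, \eqref{eqcase} holds. Then $|v|=1$ and $v$ does not depend on $r$. Letting $r\to0$ gives $v=pe^{i\theta}+qe^{-i\theta}$ with $p,q\in\C$, and $|v|=1$ forces $pq=0$. Up to a constant phase and a conjugation (which leaves $H^2$, $f$ and $b$ unchanged), $v=e^{i\theta}$. By \eqref{wirt}, $h=H$, so $\alpha$ is radial. Now \eqref{eqcase} gives $\dot\alpha=r^2H=rz(1-\alpha)$, that is, $1-\alpha=b$. Thus $(u,A)=[f,b]$.\qed

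\section{Proof of Theorem \ref{t:main}}\label{s:main}

We first check uniqueness in the symmetric class.

\begin{lem}\label{l:unique}
There is at most one smooth solution $[f,b]$ of \eqref{GL} satisfying \eqref{class}.
\end{lem}

\begin{proof}
Such a solution satisfies $\cL_{b^2}f=0$, $b''-b'/r=f^2b$ and $b(0)=1$. As in Section \ref{s:profile}, $f/r$ has a positive limit at $0$ and $y\leq1$, so $f/r$ is nonincreasing. Given two solutions $[f_1,b_1]$ and $[f_2,b_2]$, we can therefore find $k\geq1$ such that
\be\label{slide}
kf_1(kr)\geq f_2(r)\qquad\text{for all }r>0 .
\ee
The function $w(r)=b_1(kr)-b_2(r)$ then satisfies $w''-w'/r\geq f_2^2w$ and vanishes at $0$ and $\infty$. So $w\leq0$. Consequently $\cL_{b_2^2}\big(f_1(k\,\cdot)\big)\geq0$, and Lemma \ref{l:comp} gives
$$f_2(r)\leq f_1(kr)\leq\sqrt k\,f_1(\sqrt k\,r).$$
Thus \eqref{slide} holds with $\sqrt k$ in place of $k$. Iterating, we get $f_1\geq f_2$ and $b_1\leq b_2$. Exchanging the two solutions ends the proof.
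\end{proof}

We will use two standard consequences of elliptic regularity in Coulomb gauge (see \cite[Chapter V]{JT}). First, every weak solution of \eqref{GL} is smooth after a change of gauge. Second:
\begin{itemize}
\item[(C)] Let $(u_n,A_n)$ be smooth solutions in $B(0,R_n)$, $R_n\to\infty$, with $|u_n|\leq1$ and bounded energies. Up to gauge, a subsequence converges in $C^\infty_{loc}$ to a solution in $\R^2$.\footnote{In local Coulomb gauges, $A_n$ and $u_n$ are bounded in $H^1$, and a bootstrap bounds $h_n$ in every $C^k_{loc}$. In the radial gauge $A_n(x)=x^\perp\int_0^1\xi h_n(\xi x)\,d\xi$, this bounds $A_n$, and then $u_n$, in every $C^k_{loc}$.}
\end{itemize}
We also use the one-dimensional estimate of \cite[Section 2]{IKL}. Apply the embedding $W^{1,1}\subset L^\infty$ to $(1-|u|)^2$ on a circle, and note that $|\nabla|u||\leq|Du|$. For smooth $(u,A)$ and $R\geq1$, this gives
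\be\label{circle}
\sup_{\partial B(0,R)}(1-|u|)^2\leq C\int_{\partial B(0,R)}e(u,A)\,d\mathcal H^1 .
\ee
Let $E_*$ be the infimum of $E$ over configurations of nonzero degree. Clearly $E_*\leq\mathcal E_\lambda$.

\nd{\bf Step 1.} \emph{A smooth solution of finite energy without zeros is trivial.} In a suitable gauge $u=\rho>0$, so that $j=-\rho^2A$. Multiplying the second equation in \eqref{GL} by $A$ gives
$$\int_{B(0,R)}\big(h^2+\rho^2|A|^2\big)dx=\int_{\partial B(0,R)}h\,A\cdot\tau\,d\mathcal H^1,$$
where $\tau$ is the unit tangent. We let $R\to\infty$ along circles whose energy tends to $0$. By \eqref{circle}, $\rho\geq\frac12$ on these circles, so the right-hand side tends to $0$. Hence $A=0$. By \eqref{GL} and \eqref{max}, $\rho$ is a positive superharmonic function in $\R^2$. It is thus constant, and equal to $1$ since the energy is finite.

\nd{\bf Step 2.} \emph{Every nontrivial solution has energy at least $E_*$, and equality forces it to be equivalent to the vortex.} By Step 1, after a change of gauge and a translation, the solution is smooth and $u(0)=0$. Theorem \ref{t:sym} gives $E(u,A)\geq E([f,b])\geq E_*$. If $E(u,A)=E_*$, then $(u,A)$ is equivalent to $[f,b]$, which is therefore a smooth solution. By Lemma \ref{l:unique} it is the vortex.

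\nd{\bf Step 3.} \emph{There is a nontrivial solution with energy at most $E_*$.} Let $\delta>0$ be small, and take a configuration of degree $N\neq0$ with energy less than $E_*+\delta$. Choose $R_0\geq1$ such that its energy outside $B(0,R_0)$ is less than $\delta$. Under mollification, $e$ and $\mu$ converge in $L^1_{loc}$. We thus find a smooth pair $(u,A)$ and $R\in(R_0,R_0+1)$ with
$$\int_{B(0,R)}e\,dx\leq E_*+\delta,\qquad\int_{\partial B(0,R)}e\,d\mathcal H^1\leq\delta,\qquad\Big|\int_{B(0,R)}\mu\,dx-2\pi N\Big|\leq3\delta .$$
We may assume $A=\alpha\nabla\theta$. By \eqref{circle}, on $\partial B(0,R)$ we can write $u=\rho e^{i\varphi}$ with $\frac12\leq\rho\leq2$. Let $d$ be the winding number of $u$ on this circle and $q:=\partial_\theta\varphi-\alpha$. Stokes' formula gives
$$\int_{B(0,R)}\mu\,dx=2\pi d+\int_0^{2\pi}(\rho^2-1)q\,d\theta=2\pi d+O(\delta),$$
so $d=N$. For $r>R$ we redefine
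$$u=\big(1+\zeta(\rho-1)\big)e^{i\varphi},\qquad\alpha=\partial_\theta\varphi-\zeta q,\qquad\zeta:=(R+1-r)_+,$$
where $\rho,\varphi,q$ depend on $\theta$ only. The new pair is locally Lipschitz and has energy at most $E_*+C\delta$. Outside $B(0,R+1)$ it satisfies $|u|=1$ and $Du=0$.

For $L>R+1$, consider the torus $\R^2/(2L\mathbb Z)^2$. Using $e^{i\varphi}$ as a transition function outside $B(0,R+1)$, our pair becomes a section and a connection of a Hermitian line bundle of degree $N$ over this torus. By the direct method in Coulomb gauge, $E$ has a minimizer on this bundle. The minimizer is smooth, satisfies $|u|\leq1$ by the maximum principle, and vanishes somewhere because the bundle is not trivial.

Lifting to $\R^2$ and translating, we obtain a smooth solution in $B(0,L)$ with $u(0)=0$, $|u|\leq1$ and energy at most $E_*+C\delta$. We let $\delta\to0$ and $L\to\infty$, and conclude by (C) and Fatou's lemma.

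\nd{\bf Step 4.} \emph{Conclusion.} Steps 2 and 3 show that $E_*=\mathcal E_\lambda$. This proves the theorem in case (ii), and the inequality in case (i). Suppose that equality holds in case (i). Since $\mu$ is a curl, compactly supported variations preserve the degree. Hence $(u,A)$ solves \eqref{GL}, and case (ii) applies. Conversely, equivalent configurations have the same energy.\qed

\begin{proof}[Proof of Corollary \ref{c:mod}]
If the statement fails, (C) yields a solution in $\R^2$ with $|u(0)|\leq1-\delta$ and energy at most $\eta<\mathcal E_\lambda$. This contradicts Theorem \ref{t:main}.
\end{proof}

\section{Optimality of the assumptions}\label{s:opt}

The vortex itself shows that Corollary \ref{c:mod} fails for $\eta=\mathcal E_\lambda$ and $\delta<1$. In Theorem \ref{t:sym} the equation cannot be dropped: points have zero capacity, so there are smooth real $u$ with $u(0)=0$ and $E(u,0)$ arbitrarily small.

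It is also essential in Theorem \ref{t:main} that a nonzero degree forces a zero. If $u$ is allowed to take values in $\C^2$, the conclusion fails for every $\lambda>1$, by the known instability of semilocal strings \cite{H}. Indeed, the pairs
$$u=\frac{(x_1+ix_2,\,L)}{\sqrt{r^2+L^2}},\qquad A=\frac{r^2}{r^2+L^2}\nabla\theta$$
satisfy $|u|=1$, $j=0$ and $|Du|^2=h=2L^2/(r^2+L^2)^2$. They have degree one, and their energy tends to $\pi$ as $L\to\infty$. On the other hand $\mathcal E_\lambda>\pi$, because $e\geq\frac12|\mu|+\frac{\lambda-1}8(1-|u|^2)^2$.

\end{document}
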